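\documentclass[a4paper,11pt]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\mcw}{\operatorname{mcw}}
\newcommand{\cw}{\operatorname{cw}}
\newcommand{\fw}{\operatorname{fw}}
\newcommand{\tw}{\operatorname{tw}}
\newcommand{\gen}{\operatorname{gen}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\ostar}{\mathcal{O}^*}
\newcommand{\ol}{\overline}

\title{Algorithmic Applications of Multi-Clique-Width\\ Without an Expression}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Multi-clique-width generalizes both treewidth and clique-width without an exponential loss. Chekan and Kratsch [MFCS 2023] showed that many problems can be solved as fast for this parameter as for clique-width, provided that an expression of the graph is supplied. Without an expression, the best known fixed-parameter running times are doubly exponential in the width $k$.

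We reduce them to $2^{\OO(k^6)}n^{\OO(1)}$. Our algorithm is randomized and applies to all weighted locally checkable vertex partitioning problems with connectivity and acyclicity constraints. These include \textsc{Dominating Set}, \textsc{$q$-Coloring}, \textsc{Connected Vertex Cover}, \textsc{Connected Dominating Set}, and \textsc{Feedback Vertex Set}.

The algorithm never computes an expression. Instead, we sample in polynomial time a hierarchy of cuts. For every solution fixed in advance, the hierarchy is likely to contain a decomposition along which this one solution has a short description.
\end{abstract}

\section{Introduction}

An algorithm for a width parameter usually has two stages. The first finds a decomposition of small width, and the second runs a dynamic program along it. Fine-grained results concern the second stage and take the decomposition as part of the input. For treewidth, dropping this assumption costs only a constant factor in the exponent, because a constant-factor approximation can be found in single-exponential time~\cite{RS95}. For clique-width and locally checkable problems, it costs at most a logarithmic factor in the exponent~\cite{OSV14}.

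F\"urer proposed two common generalizations of treewidth (tw) and clique-width (cw), called fusion-width (fw)~\cite{Furer14} and multi-clique-width (mcw)~\cite{Furer17}. His results, together with one of Chekan and Kratsch~\cite{CK23}, give
\begin{equation}\label{eq:relations}
\mcw\le\tw+2,\qquad \mcw\le\cw\le 2^{\mcw},\qquad \mcw\le\fw+1 .
\end{equation}
Chekan and Kratsch showed that the extra generality is often free in the second stage. Given a multi-$k$-expression, they solve \textsc{Dominating Set}, \textsc{$q$-Coloring}, \textsc{Connected Vertex Cover}, and \textsc{Connected Dominating Set} in time $\ostar(c^k)$, with the same optimal bases $c$ as for clique-width.

Their paper ends with the observation that the first stage is missing: the known approximation of multi-clique-width goes through clique-width and has a doubly exponential ratio. One can do somewhat better by running algorithms for rank-width directly~\cite{OS06,BTV13,BK21}. However, the only bound on the rank-width is $2^k$, so the running time is $2^{2^{\OO(k)}}n^{\OO(1)}$. To our knowledge, no better fixed-parameter bound has been published for any of these problems. Thus the exponential advantage of multi-clique-width over clique-width has been available only when someone supplies an expression. We show that the double exponential can be avoided.

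\begin{theorem}\label{thm:intro}
Let $G$ be a graph of multi-clique-width at most $k$, given without an expression. Then the following problems, including their vertex-weighted versions, can be solved in time $2^{\OO(k^6)}n^{\OO(1)}$:
\begin{itemize}
\item \textsc{Independent Set} and \textsc{Dominating Set};
\item \textsc{$q$-Coloring} for every fixed $q$;
\item \textsc{Connected Vertex Cover} and \textsc{Connected Dominating Set};
\item \textsc{Feedback Vertex Set}.
\end{itemize}
The algorithm is randomized. It never returns an infeasible solution, and if a feasible solution exists, it returns an optimal one with probability at least $3/4$.
\end{theorem}

In particular, these problems take polynomial time for $k=\OO((\log n)^{1/6})$, whereas the route through rank-width requires $k=\OO(\log\log n)$. By \eqref{eq:relations}, the theorem also applies to fusion-width. It is a special case of a result for a general problem, \textsc{$(q,d)$-Partition}. This problem asks for a cheapest partition of the vertices into $q$ parts. Each vertex constrains its numbers of neighbors in the parts, counted up to $d$, and unions of parts may be required to be connected or acyclic.

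\begin{theorem}\label{thm:main}
For all fixed $q$ and $d$, \textsc{$(q,d)$-Partition} can be solved on graphs of multi-clique-width at most $k$, given without an expression, in time
\[
2^{\OO(k\kappa^2\sqrt{\log n})}\cdot n^{\OO(1)},\qquad\text{where }\kappa=\min\{k+\log\log n,\ \log n\},
\]
with the guarantees of Theorem~\ref{thm:intro}. This is at most $2^{\OO(k^6)}n^{\OO(1)}$, and also at most $2^{\OO(k\log^{5/2}n)}$.
\end{theorem}

We do not reach the bound $2^{\OO(k)}$ that is possible with an expression for the problems of~\cite{CK23}. We also do not obtain an approximation of multi-clique-width. The proof works by avoiding the need for one.

A cut in a decomposition has to be simple for all vertex sets at once. Our cuts are random, and each vertex set is likely to interact with them in a simple way, although every single cut may be complicated for some set. To obtain such cuts, we give two families of linear inequalities that hold for the cuts of the unknown expression. The inequalities control all prefixes of a vertex order simultaneously, so they survive the rounding of a semidefinite relaxation. Trying three independent cuts in each step of a recursion then gives a hierarchy of polynomial size that is likely to contain a good decomposition for the optimal solution. The dynamic program does not need to know which decomposition this is.

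\subparagraph*{Related Work}
Bergougnoux, Chekan, and Kratsch~\cite{BCK26} determined the complexity of \textsc{Max Cut}, \textsc{Hamiltonian Cycle}, and \textsc{Edge Dominating Set} for multi-clique-width when an expression is given. The closest results without a given decomposition are the following two. Oum, S\ae ther, and Vatshelle~\cite{OSV14} solve locally checkable problems in time $2^{\OO(\cw\log\cw)}n^{\OO(1)}$. Bergougnoux, Korhonen, and Razgon~\cite{BKR23} solve \textsc{Independent Set} in quasi-polynomial time on graphs of bounded sim-width. The latter algorithm also avoids computing a decomposition, and it covers our graphs, but it is not a fixed-parameter algorithm.

Several ingredients of our proof have known origins. Describing a neighborhood by a few representative vertices is the basis of the algorithms in~\cite{BTV13,BK21}, which also treat essentially the same class of problems. Keeping a boundary small by splitting it evenly is due to Robertson and Seymour~\cite{RS95}. Metric relaxations for separators with non-standard costs were used for fractional hypertree width~\cite{KLSSX24}. The auxiliary graph in Section~\ref{sec:gen} is the usual one for rectangle covers and fooling sets (see~\cite{FKPT13}), and letting a failed rounding produce a new constraint is the round-or-cut method~\cite{CFLP00}. Random decompositions that are good for one fixed solution appear in the work of Arora~\cite{Arora98}, and our use of a constant number of independent attempts per recursion node follows Karger and Stein~\cite{KS96}.

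\subparagraph*{Organization}
Section~\ref{sec:prelim} fixes notation and states the two external results that we use. Section~\ref{sec:layouts} extracts the relevant properties of multi-clique-width. We sample a single cut in Section~\ref{sec:cuts} and a hierarchy of cuts in Section~\ref{sec:hierarchy}. Section~\ref{sec:algorithms} contains the dynamic program, and Section~\ref{sec:conclusion} lists open questions.

\section{Preliminaries}\label{sec:prelim}

We write $[k]=\{1,\dots,k\}$ and $[k]_0=[k]\cup\{0\}$. Logarithms are binary, and $\ostar$ hides polynomial factors. Graphs are simple and undirected, and the empty graph counts as connected.

Let $G=(V,E)$ be a graph. For $X\subseteq V$ we write $\ol X=V\setminus X$, and we also call $X$ a \emph{cut}. It \emph{separates} a pair $u,v$ if it contains exactly one of the two vertices. We set $\delta^X_{uv}=1$ in this case and $\delta^X_{uv}=0$ otherwise. A separated edge is \emph{crossing}. Two vertices of $X$ are \emph{twins} if they have the same neighbors in $\ol X$. The resulting equivalence classes are the \emph{twin classes of $X$}.

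For an integer $d\ge1$ let $\deg_d(v,T)=\min\{d,|N(v)\cap T|\}$. For $T,X\subseteq V$, a \emph{generator of $T$ in $X$} is a set $Z\subseteq T\cap X$ such that
\[
\deg_d(v,Z)=\deg_d(v,T\cap X)\qquad\text{for all }v\in\ol X .
\]
Equivalently, each $v\in\ol X$ has $d$ neighbors in $Z$, or all its neighbors in $T\cap X$ lie in $Z$. We denote the minimum size of a generator by $\gen(T,X)$.

A \emph{multi-$k$-expression} builds a graph in which every vertex has a set of labels from $[k]$. It uses four operations.
\begin{enumerate}
\item \emph{Introduce} creates one vertex with a given label set.
\item \emph{Union} forms the disjoint union of two graphs.
\item \emph{Join} $\eta_{i,j}$ adds all edges between vertices holding label $i$ and vertices holding label $j$. No vertex may hold both.
\item \emph{Relabel} $\rho_{i\to S}$ replaces each label set $L\ni i$ by $(L\setminus\{i\})\cup S$.
\end{enumerate}
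The multi-clique-width of $G$ is the least $k$ for which such an expression builds $G$.

\subparagraph*{The Problem}
An instance of \textsc{$(q,d)$-Partition} consists of a graph $G$, integer weights $w(v,s)$ for $v\in V$ and $s\in[q]$, a set $\mathcal C_v\subseteq[q]\times([d]_0)^q$ for every vertex $v$, and two families $\mathcal J_{\mathrm{con}},\mathcal J_{\mathrm{acy}}$ of subsets of $[q]$. A coloring $c\colon V\to[q]$ is \emph{feasible} if
\begin{itemize}
\item $\bigl(c(v),\deg_d(v,c^{-1}(1)),\dots,\deg_d(v,c^{-1}(q))\bigr)\in\mathcal C_v$ for every $v\in V$;
\item $G[c^{-1}(J)]$ is connected for every $J\in\mathcal J_{\mathrm{con}}$;
\item $G[c^{-1}(J)]$ is a forest for every $J\in\mathcal J_{\mathrm{acy}}$.
\end{itemize}
The task is to find a feasible coloring that minimizes $\sum_v w(v,c(v))$.

Every problem of Theorem~\ref{thm:intro} is a special case with $d=1$. For \textsc{Connected Dominating Set}, say, we use two colors, require each vertex of color $2$ to have a neighbor of color $1$, and set $\mathcal J_{\mathrm{con}}=\{\{1\}\}$. Other special cases are node-weighted \textsc{Steiner Tree}, \textsc{Induced Matching}, \textsc{Longest Induced Path}, and the $(\sigma,\rho)$-domination problems with finite or cofinite $\sigma$ and $\rho$.

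\subparagraph*{Tools}
The first result is the structure theorem of Arora, Rao, and Vazirani for one fixed value of their spreading parameter.

\begin{theorem}[\cite{ARV09}]\label{thm:arv}
There are constants $\beta,b>0$ with the following property. Let $z_1,\dots,z_r$ be unit vectors, $r\ge2$, such that the numbers $\mu_{ij}=\frac14\|z_i-z_j\|^2$ satisfy all triangle inequalities and $\sum_{i<j}\mu_{ij}\ge r^2/10$. Then one can find in expected polynomial time sets $P,Q\subseteq[r]$, each of size at least $\beta r$, with $\mu_{ij}\ge b/\sqrt{\log r}$ for all $i\in P$ and $j\in Q$.
\end{theorem}

The second result is obtained by optimizing over the theta body of a graph. This body contains all independent sets and satisfies all clique constraints.

\begin{theorem}[{\cite[Chapter 9]{GLS88}}]\label{thm:theta}
Given a graph $\Gamma$ with vertex weights $\mu_a\in[0,1]$, one can compute in polynomial time a vector $y\ge0$ such that $\sum_{a\in C}y_a\le1$ for every clique $C$, and $\sum_{a\in I}\mu_a\le 1+\sum_a y_a\mu_a$ for every independent set $I$.
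\end{theorem}

\subparagraph*{Simplifications}
From now on, $G=(V,E)$ has $n\ge4$ vertices and multi-clique-width at most $k$, where $1\le k\le n$. The number $k$ is given, but see Remark~\ref{rem:unknown}. We treat $q$ and $d$ as constants and assume $d\ge2$, which loses no generality. The number $\kappa$ is as in Theorem~\ref{thm:main}.

\section{Relation Between Multi-Clique-Width and Cuts}\label{sec:layouts}

A \emph{layout} of $G$ is given by a rooted binary tree with leaf set $V$. Its \emph{cuts} are the sets of leaves below the nodes. A cut $X$ is \emph{simple} if its set of crossing edges is the union of at most $k$ complete bipartite graphs $P_i\times Q_i$ with $P_i\subseteq X$ and $Q_i\subseteq\ol X$. The next lemma is the only property of multi-clique-width that we need. Hence all our results hold for every graph that satisfies its conclusion.

\begin{lemma}\label{lem:layout}
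The graph $G$ has a layout all of whose cuts are simple.
\end{lemma}

\begin{proof}
The introduce- and union-nodes of a multi-$k$-expression form a layout. Let $t$ be such a node, and let $X$ be the set of vertices introduced below it. All crossing edges of $X$ are created by joins above $t$. A relabel operation maps a label set to the union of the images of its single labels. So for every $i\in[k]$ there is a set $Q_i\subseteq\ol X$ of vertices to which a vertex of $X$ becomes adjacent by holding label $i$ at $t$, and $N(u)\setminus X$ is the union of the sets $Q_i$ over the labels of $u$. Let $P_i$ be the set of vertices holding label $i$ at $t$.
\end{proof}

\begin{lemma}\label{lem:basic}
The following statements hold.
\begin{enumerate}
\item If $X$ is simple, then $X$ and $\ol X$ each have at most $2^k$ twin classes.
\item For every $W\subseteq V$ with $|W|\ge2$, some simple cut has at least $|W|/3$ vertices of $W$ on each side.
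\item For every $Y\subseteq V$, there are at most $4^{k+1}(|Y|+1)$ distinct sets $N(v)\cap Y$ with $v\in V$.
\end{enumerate}
\end{lemma}

\begin{proof}
The twin class of a vertex is determined by the sets $P_i$ or $Q_i$ that contain it. This proves the first statement. For the second, start at the root of the layout from Lemma~\ref{lem:layout}. Move to the child with more vertices of $W$ until at most $2|W|/3$ of them remain.

For the third statement let $Y\neq\emptyset$. The non-empty intersections of $Y$ with the cuts of the layout form a laminar family, so there are fewer than $2|Y|$ of them. The cuts with a given intersection $Y'$ form a chain, with a smallest member $X^-$ and a largest member $X^+$.

Let $v\notin Y$. Take the smallest cut of the layout that contains $v$ and meets $Y$, and let $Y'$ be its intersection with $Y$. The child that does not contain $v$ has the same intersection, so $v\in X^+\setminus X^-$. Now $N(v)\cap Y'$ is determined by the twin class of $v$ in $\ol{X^-}$, and $N(v)\cap(Y\setminus Y')$ is determined by its twin class in $X^+$. Including the vertices of $Y$, we obtain at most $2|Y|\cdot4^k+|Y|$ sets.
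\end{proof}

\section{Random Cuts}\label{sec:cuts}

We do not know how to find the cut of Lemma~\ref{lem:basic}(2) efficiently. This section provides a substitute.

\begin{theorem}\label{thm:cut}
There are numbers $K=2^{\OO(\kappa)}$ and $\gamma=\OO(k\sqrt{\log n})$ such that, given $W\subseteq V$ with $|W|\ge2$, one can sample in expected polynomial time a cut $X$ with the following properties.
\begin{enumerate}
\item Both $X$ and $\ol X$ contain at least $\beta|W|$ vertices of $W$.
\item Both $X$ and $\ol X$ have at most $K$ twin classes.
\item For every fixed $T\subseteq V$ we have $\mathbb E\bigl[\gen(T,X)+\gen(T,\ol X)\bigr]\le\gamma$.
\end{enumerate}
\end{theorem}

The cut will be a random prefix of a linear order of $V$. We first bound the twin classes and the generators of a prefix by the number of separated pairs in suitable lists. The lists depend on the order but not on the prefix. Simple cuts, which may be unrelated to the order, separate few pairs of these lists.

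\subsection{Twin Classes}

\begin{lemma}\label{lem:pairs}
Given a linear order of $V$, one can compute in polynomial time a set $\Pi$ of vertex pairs with the following properties.
\begin{enumerate}
\item A prefix that separates at most $r$ pairs of $\Pi$ has at most $4^{k+1}(r+1)$ twin classes.
\item Every simple cut separates at most $4^{k+1}\log n$ pairs of $\Pi$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $v_1,\dots,v_n$ be the order. Two vertices \emph{agree on} $v$ if both or neither are adjacent to $v$. A \emph{$j$-pair} consists of two vertices that precede $v_j$, agree on $v_{j+1},\dots,v_n$, and disagree on $v_j$.

For each $j$ that has a $j$-pair, fix one whose later member is as early as possible. Let $N_j$ be the set of all vertices that agree with its members on $v_{j+1},\dots,v_n$. Name the members $a_j$ and $b_j$ so that at most half of the vertices of $N_j$ agree with $a_j$ on $v_j$. Let $\Pi$ consist of the pairs $\{a_j,v_j\}$.

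Let $X$ be a prefix, and let $Y$ be the set of vertices $v_j\notin X$ with $a_j\in X$. Then $|Y|\le r$. Suppose that $u,u'\in X$ are not twins, and let $v_j$ be the last vertex on which they disagree. Then $v_j\notin X$, and $u,u'$ form a $j$-pair. By the choice of the fixed $j$-pair we have $a_j\in X$, so $v_j\in Y$. Thus the twin classes of $X$ have distinct neighborhoods in $Y$, and Lemma~\ref{lem:basic}(3) gives the first property.

Now let $X$ be simple. We count the indices $j$ with $a_j\in X$ and $v_j\notin X$.

\textbf{Case 1: $b_j\in X$.} Let $j<l$ be two such indices. The vertices $a_j,b_j\in X$ agree on $v_l$ and disagree on $v_j$. So $v_j$ and $v_l$ lie in different twin classes of $\ol X$. Hence there are at most $2^k$ such indices.

\textbf{Case 2: $b_j\notin X$.} Group these indices by the twin class of $a_j$ in $X$ and the twin class of $b_j$ in $\ol X$. There are at most $4^k$ groups. Let $j<l$ lie in the same group. We claim that $a_j$ and $a_l$ agree on every $v_i$ with $i\ge l$. If $v_i\notin X$, this holds because they are twins. If $v_i\in X$, then $i>l$, and each of the pairs $(a_j,b_j)$, $(b_j,b_l)$, and $(b_l,a_l)$ agrees on $v_i$.

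By the claim, every vertex of $N_j$ belongs to $N_l$ and agrees with $a_l$ on $v_l$. Therefore $|N_j|\le|N_l|/2$. Since $2\le|N_j|\le n$ for all $j$, a group has at most $\log n$ members.

The same count applies with $X$ and $\ol X$ exchanged. The total is at most $2(2^k+4^k\log n)\le4^{k+1}\log n$.
\end{proof}

\subsection{Generators}\label{sec:gen}

An \emph{arc} is an ordered pair $(u,v)$ with $uv\in E$. Let $\Gamma$ be the graph on the arcs in which distinct arcs $(u,v)$ and $(u',v')$ are adjacent if $uv'\in E$ and $u'v\in E$.

\begin{lemma}\label{lem:arcs}
The following statements hold.
\begin{enumerate}
\item For every linear order of $V$ and every $T\subseteq V$, there is a set $F$ of arcs that is a union of $d$ independent sets of $\Gamma$, such that every prefix $X$ separates at least $\gen(T,X)$ arcs of $F$.
\item If $y\ge0$ sums to at most $1$ on every clique of $\Gamma$, then $\sum_{(u,v)}y_{(u,v)}\delta^X_{uv}\le2k$ for every simple cut $X$.
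\end{enumerate}
\end{lemma}

\begin{proof}
Let every vertex \emph{select} its first $d$ neighbors in $T$, or all of them if there are fewer. For each selected $s\in T$, let $v(s)$ be the last vertex that selects $s$. Let $F$ consist of the arcs $(s,v(s))$.

Let $X$ be a prefix, and let $Z$ be the set of selected $s\in X$ with $v(s)\notin X$. A vertex $v\notin X$ selects its first $\deg_d(v,T\cap X)$ neighbors in $T\cap X$, and all of these belong to $Z$. So $Z$ is a generator, and $X$ separates $|Z|$ arcs of $F$ that start in $Z$.

Suppose that $s'$ precedes $s$ and that their arcs are adjacent in $\Gamma$. Then $s'$ is a neighbor of $v(s)$. Since $v(s)$ selects $s$, there are at most $d-1$ such vertices $s'$ for a given $s$. A greedy coloring along the order therefore partitions $F$ into $d$ independent sets.

For the second statement, the arcs separated by a simple cut are covered by the $2k$ cliques $P_i\times Q_i$ and $Q_i\times P_i$.
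\end{proof}

\subsection{Rounding}

\begin{proof}[Proof of Theorem~\ref{thm:cut}]
Let $\mathcal M$ be the convex set of all vectors $\mu$, indexed by the pairs of distinct vertices, such that
\begin{itemize}
\item $\mu_{uv}=\frac14\|z_u-z_v\|^2$ for some unit vectors $(z_v)_{v\in V}$;
\item $\mu$ satisfies all triangle inequalities on $V$, where $\mu_{vv}=0$;
\item $\sum_{\{u,v\}\subseteq W}\mu_{uv}\ge|W|^2/10$.
\end{itemize}
Let $X^*$ be a cut as in Lemma~\ref{lem:basic}(2). Then $\delta^{X^*}\in\mathcal M$, as the choice $z_v=\pm z$ shows. Put $\lambda=\sqrt{\log n}/b$ and $\Lambda=2\cdot4^{k+1}\log n$.

We maintain a list of linear inequalities that hold for $\delta^{X^*}$. It is initially empty. We repeat the following steps.
\begin{enumerate}
\item Compute the vector $\mu\in\mathcal M$ of minimum Euclidean norm that satisfies the list.
\item Apply Theorem~\ref{thm:arv} to the vectors of $W$ to obtain $P,Q\subseteq W$. Set $x_v=\min\{1,\lambda\min_{u\in P}\mu_{uv}\}$ for all $v\in V$. Then $x$ is $0$ on $P$ and $1$ on $Q$, and the triangle inequalities give
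\begin{equation}\label{eq:lipschitz}
|x_u-x_v|\le\lambda\mu_{uv}\qquad\text{for all }u,v\in V.
\end{equation}
\item Order $V$ by increasing $x$, breaking ties arbitrarily. Let $\Pi$ be the union of the sets from Lemma~\ref{lem:pairs} for this order and for its reverse. Let $y$ be the vector from Theorem~\ref{thm:theta} for $\Gamma$, where the arc $(u,v)$ has weight $\mu_{uv}$.
\item By Lemmas~\ref{lem:pairs}(2) and~\ref{lem:arcs}(2), the inequalities
\begin{equation}\label{eq:valid}
\sum_{\{u,v\}\in\Pi}\mu_{uv}\le\Lambda\qquad\text{and}\qquad\sum_{(u,v)}y_{(u,v)}\mu_{uv}\le2k
\end{equation}
hold with $\delta^{X^*}$ in place of $\mu$. If $\mu$ violates one of them by more than $1$, add it to the list and repeat. Otherwise, stop.
\end{enumerate}

We show that there are $\OO(n^4)$ rounds. The coefficients in \eqref{eq:valid} lie in $[0,2]$, so the coefficient vectors have norm at most $2n$. The minimizer $\mu'$ of the next round satisfies the new inequality, and hence $\|\mu'-\mu\|\ge1/(2n)$. Since $\mu$ has minimum norm in a convex set that contains $\mu'$, we have
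\[
\|\mu'\|^2\ge\|\mu\|^2+\|\mu'-\mu\|^2\ge\|\mu\|^2+\frac1{4n^2}.
\]
All vectors of $\mathcal M$ have squared norm at most $n^2$, which gives the bound.

Finite precision is handled as usual. Relax each listed inequality by $1/2$. The constant vector $1/2$ is an interior point of $\mathcal M$. Mixing $\delta^{X^*}$ with an $n^{-3}/4$ fraction of it gives a point that satisfies all constraints with inverse-polynomial slack. So the ellipsoid method~\cite{GLS88} finds a feasible point within distance $n^{-5}$ of the exact minimizer. The exact minimizer then violates each newly added relaxed inequality by at least $1/4$, and the same count applies.

Now consider the last round. For $\theta\in[0,1)$, the set $X_\theta=\{v: x_v\le\theta\}$ is a prefix of the order, and $\ol{X_\theta}$ is a prefix of the reverse order. The first property holds for every $X_\theta$, because $P\subseteq X_\theta$ and $Q\subseteq\ol{X_\theta}$. For uniformly random $\theta$, a pair $u,v$ is separated with probability $|x_u-x_v|$, which is at most $\lambda\mu_{uv}$ by \eqref{eq:lipschitz}.

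The expected number of separated pairs of $\Pi$ is therefore at most $\lambda(\Lambda+1)$. We output $X=X_\theta$, where $\theta$ is conditioned on the event that at most $2\lambda(\Lambda+1)$ pairs of $\Pi$ are separated. This event has probability at least $1/2$. By Lemma~\ref{lem:pairs}(1), the second property holds with
\[
K=\min\bigl\{n,\ 4^{k+1}(2\lambda(\Lambda+1)+1)\bigr\}=2^{\OO(\kappa)} .
\]

Finally, fix $T$. By Theorem~\ref{thm:theta} and the stopping condition, every independent set of $\Gamma$ has $\mu$-weight at most $2k+2$. Before conditioning, Lemma~\ref{lem:arcs}(1) thus gives $\mathbb E[\gen(T,X_\theta)]\le d\lambda(2k+2)$. The reverse order gives the same bound for $\ol{X_\theta}$. Conditioning at most doubles the expectations, so the third property holds with $\gamma=4d\lambda(2k+2)$.
\end{proof}

\section{Random Hierarchies}\label{sec:hierarchy}

A \emph{hierarchy} is a rooted tree in which every node has a \emph{piece} $A\subseteq V$. The piece of the root is $V$, and a node is a leaf if and only if $|A|\le1$. Every inner node has three \emph{splits}. A split is a pair of children whose pieces, possibly empty, partition $A$. A \emph{selection} is a subtree that contains the root and exactly one split of each inner node that it contains.

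A piece will be an intersection of many cuts, so we cannot expect it to have small generators. The following weaker notion suffices.

\begin{definition}\label{def:certificate}
Let $T,A\subseteq V$. A set $Z\subseteq T$ is a \emph{certificate of $T$ at $A$} if
\begin{enumerate}
\item[(a)] every $v\in A$ satisfies $\deg_d(v,Z\setminus A)=\deg_d(v,T\setminus A)$, and
\item[(b)] every $v\in\ol A$ that has a neighbor in $(T\cap A)\setminus Z$ has at least $d$ neighbors in $Z$.
\end{enumerate}
\end{definition}

The $d$ neighbors in (b) may lie on either side. Both conditions remain true if we add vertices of $T$ to $Z$.

\begin{theorem}\label{thm:hierarchy}
For every constant $p$ there is a number $m=\OO(k\kappa\sqrt{\log n})$ such that one can sample in expected polynomial time a hierarchy with the following properties.
\begin{enumerate}
\item It has $n^{\OO(1)}$ nodes, and for every piece $A$, both $A$ and $\ol A$ have $2^{\OO(\kappa)}$ twin classes.
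\item Let $T_1,\dots,T_p\subseteq V$ be fixed. With probability at least $7/8$, there is a selection such that each of these sets has a certificate of size at most $m$ at each piece of the selection.
\end{enumerate}
\end{theorem}

The hierarchy has logarithmic depth, but we cannot afford a contribution to the certificate from every level. We therefore arrange that only the last $\OO(\kappa)$ cuts matter. To this end, we represent the outside of a piece by a few vertices and separate these vertices from each other.

\begin{proof}
Let $K$ and $\gamma$ be as in Theorem~\ref{thm:cut}. Choose an even number $h=\OO(\kappa)$ with
\begin{equation}\label{eq:h}
(1-\beta)^{h/2}\cdot d(2hK+1)\le1 .
\end{equation}
Each split is obtained from a cut $X$, and its pieces are $A\cap X$ and $A\setminus X$. For a node at depth $j$, we denote by $X_1,\dots,X_j$ the sides of the cuts taken on the path from the root. Its ancestor at depth $i$ has the piece $A_i=X_1\cap\dots\cap X_i$, where $A_0=V$. If $i$ is a multiple of $h$, this ancestor fixes a set $R_i$ of \emph{representatives}, which contains $\min\{d,|C|\}$ vertices of every twin class $C$ of $\ol{A_i}$. In particular, $R_0=\emptyset$.

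At an inner node of depth $j$, let $W=R_i\cap X_{i+1}\cap\dots\cap X_j$ for $i=h\lfloor j/h\rfloor$. If $j$ is even or $|W|\le1$, let $W=A_j$ instead. We sample three independent cuts for $W$ by Theorem~\ref{thm:cut} and continue with the six children. At every even depth, the piece shrinks by a factor of at least $1/(1-\beta)$. So the depth is $\OO(\log n)$, and there are $n^{\OO(1)}$ nodes.

The \emph{base} of a node at depth $j$ is the number $i=\max\{0,h\lfloor j/h\rfloor-h\}$. We have $j-i<2h$, and $i=0$ or $j\ge i+h$.

\begin{claim}\label{claim:base}
For a node at depth $j$ with base $i$, at most one vertex of $R_i$ lies in all of $X_{i+1},\dots,X_j$. Moreover, $\ol{A_j}$ has at most $2hK+1$ twin classes.
\end{claim}

\begin{proof}
We use induction on $j$. The first statement is trivial for $i=0$. Otherwise $j\ge i+h$, and $|R_i|\le d(2hK+1)$ by induction. At each of the $h/2$ odd depths between $i$ and $i+h$, the number of remaining vertices of $R_i$ is multiplied by at most $1-\beta$, unless it is already at most one. So the first statement follows from \eqref{eq:h}. We call the remaining vertex, if there is one, \emph{exceptional}.

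Every vertex of $\ol{A_j}$ has the same neighbors in $A_j$ as some vertex $v'\in(A_i\setminus A_j)\cup R_i$. Unless $v'$ is exceptional, we have $v'\notin X_l$ for some $l$ with $i<l\le j$. Since $A_j\subseteq X_l$, the set $N(v')\cap A_j$ is then determined by $l$ and the twin class of $v'$ in $\ol{X_l}$.
\end{proof}

Apply Lemma~\ref{lem:basic}(3) to a set $Y$ with one vertex from each twin class of $\ol{A_j}$. It shows that $A_j$ has at most $\min\{n,4^{k+1}(2hK+2)\}=2^{\OO(\kappa)}$ twin classes. This completes the proof of the first property.

For the second property, let $T$ be one of the fixed sets and let $i$ be a multiple of $h$. Put $T^i=T\cap A_i$. Let $\widehat T^i$ consist of $T^i$ and, for each twin class $C$ of $\ol{A_i}$, the first $\min\{d,|T\cap C|\}$ representatives in $C$. For every $A\subseteq A_i$ we then have
\begin{equation}\label{eq:hat}
\deg_d(v,\widehat T^i\setminus A)=\deg_d(v,T\setminus A)\qquad\text{for all }v\in A .
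\end{equation}

Consider a cut $X$ sampled at depth $j$. The \emph{relevant} sets are $T^i$ and $\widehat T^i$, for all fixed sets $T$ and all non-negative $i\in\{h\lfloor j/h\rfloor,\ h\lfloor j/h\rfloor-h\}$. There are at most $4p$ of them, and they are determined before $X$ is sampled. Let $g=16p\gamma$. We call $X$ \emph{good} if every relevant set has generators of size at most $g$ in $X$ and in $\ol X$. By Markov's inequality, $X$ is good with probability at least $3/4$, whatever happened above its node.

\begin{claim}\label{claim:certificate}
If all cuts on the path to a node are good, then every fixed set $T$ has a certificate of size at most $m=4hg+d+1$ at the piece of this node.
\end{claim}

\begin{proof}
Let $j$ be the depth of the node, $i$ its base, and $A=A_j$. The sets $T^i$ and $\widehat T^i$ were relevant for each of the fewer than $2h$ cuts $X_l$ with $i<l\le j$. Let $Z_l$ be a generator of $T^i$ in $X_l$, and let $\widehat Z_l$ be a generator of $\widehat T^i$ in $\ol{X_l}$, both of size at most $g$.

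We first ensure (a). Let $\widehat Z$ be the union of the sets $\widehat Z_l$, together with the exceptional vertex if it belongs to $\widehat T^i$. Then $\widehat Z\subseteq\widehat T^i\setminus A$. Every non-exceptional vertex of $\widehat T^i\setminus A$ lies outside some $X_l$, while a vertex $v\in A$ lies in every $X_l$. So $v$ has $d$ neighbors in some $\widehat Z_l$, or all its neighbors in $\widehat T^i\setminus A$ belong to $\widehat Z$. In both cases, \eqref{eq:hat} gives $\deg_d(v,\widehat Z)=\deg_d(v,T\setminus A)$. Replace the representatives in $\widehat Z$ by distinct vertices of $T$ from the same twin classes of $\ol{A_i}$. The result is a subset of $T\setminus A$ of size at most $2hg+1$ that satisfies (a).

To ensure (b), add all sets $Z_l$. If there is an exceptional vertex, also add $d$ of its neighbors in $T\cap A$, or all of them if there are fewer. Let $Z$ be the resulting set, so $|Z|\le m$. Let $v\in\ol A$. If $v\in A_i$, put $v'=v$. Otherwise, let $v'$ be a representative in the twin class of $v$ in $\ol{A_i}$. Then $v$ and $v'$ have the same neighbors in $T^i$. If $v'$ is exceptional, (b) holds for $v$ by the last addition. Otherwise $v'\notin X_l$ for some $l$. Then $v$ has $d$ neighbors in $Z_l$, or $Z_l$ contains all its neighbors in $T^i\cap X_l\supseteq T\cap A$.
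\end{proof}

We say that a node \emph{succeeds} if it is a leaf, or if one of its splits comes from a good cut and both children in this split succeed. We claim that every node fails with probability at most $1/8$, conditioned on everything above it. This is clear for leaves. The depth is bounded, so we may assume it for the children of an inner node. Each split then fails with probability at most $1/4+2\cdot1/8=1/2$. The three splits and their subtrees are independent, so all three fail with probability at most $1/8$.

If the root succeeds, there is a selection that uses only good cuts, and Claim~\ref{claim:certificate} applies to all its nodes. Finally, $m=\OO(h\gamma)=\OO(k\kappa\sqrt{\log n})$.
\end{proof}

\section{Algorithms Parameterized by Multi-Clique-Width}\label{sec:algorithms}

Fix an instance of \textsc{$(q,d)$-Partition}. The sets \emph{associated} with a coloring $c$ are
\[
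T_s=c^{-1}(s)\quad\text{and}\quad U_s=\{v\in V:|N(v)\cap T_s|<d\}\qquad\text{for }s\in[q],
\]
and the sets $c^{-1}(J)$ for $J\subseteq[q]$. There are at most $p=2q+2^q$ of them. Let $m$ be the number from Theorem~\ref{thm:hierarchy} for this $p$.

A \emph{test} at a piece $A$ is a condition on colorings $f\colon A\to[q]$ that can be checked in polynomial time. We write $c[f]$ for the coloring that equals $f$ on $A$ and $c$ on $\ol A$. A test is \emph{safe for $c$} if $c|_A$ passes it and $c[f]$ is feasible for every $f$ that passes it.

\begin{lemma}\label{lem:tests}
For every piece $A$ one can list, in time $2^{\OO(m\kappa)}n^{\OO(1)}$, a family of $2^{\OO(m\kappa)}$ tests with the following property. If $c$ is feasible and all its associated sets have certificates of size at most $m$ at $A$, then one of the tests is safe for $c$.
\end{lemma}

We fix such a coloring $c$ and construct a safe test as a conjunction of three kinds of conditions. Each condition depends on $c$ only through a list of $\OO(m)$ twin classes of $A$ and $\ol A$, with repetitions allowed, and a partition of this list. There are $2^{\OO(\kappa)}$ twin classes, and $\log m=\OO(\kappa)$. So there are $2^{\OO(m\kappa)}$ such descriptions, and listing all of them proves the lemma.

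\subsection{Local Constraints}

For $s\in[q]$, let $Z_s$ be the certificate of $T_s$ and let $Z'_s$ be the certificate of $U_s$. Put
\[
F_s=N(Z'_s\setminus A)\cap A .
\]
By (a), the set $F_s$ equals $N(U_s\setminus A)\cap A$. It is a union of twin classes of $A$. For a coloring $f$ of $A$ with color classes $P_s=f^{-1}(s)$, we require the following.
\begin{enumerate}
\item[(L1)] For every $v\in A$, the color $f(v)$ and the numbers $\deg_d(v,P_s\cup(Z_s\setminus A))$, $s\in[q]$, form a tuple of $\mathcal C_v$.
\item[(L2)] For every $s$ and every twin class $C$ of $A$ we have $|P_s\cap C|\ge|Z_s\cap C|$, with equality if $C\subseteq F_s$.
\end{enumerate}
These conditions depend only on the twin classes of the vertices in the certificates.

The coloring $c|_A$ satisfies (L1) by (a), and it clearly satisfies the inequalities in (L2). For the equalities, let $u\in T_s\cap F_s$. Then $u$ has a neighbor $v\in U_s\setminus A$. This vertex has fewer than $d$ neighbors in $Z_s$, so (b) gives $u\in Z_s$.

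Now let $f$ satisfy both conditions. By (a) and (L1), the coloring $c[f]$ satisfies the constraints of all vertices in $A$. For $v\in\ol A$, we show that the truncated number of neighbors of each color $s$ is the same as in $c$. Note that $N(v)\cap A$ is a union of twin classes of $A$.
\begin{itemize}
\item If $v\in U_s$, then $N(v)\cap A\subseteq F_s$. Both $f$ and $c|_A$ satisfy (L2), so they give $v$ equally many neighbors of color $s$.
\item If $v\notin U_s$, then (b) implies that $v$ has at least $d$ neighbors in $(Z_s\cap A)\cup(T_s\setminus A)$. By (L2), it has at least $d$ neighbors in $P_s\cup(T_s\setminus A)$.
\end{itemize}

\subsection{Connectivity}

Let $J\in\mathcal J_{\mathrm{con}}$, let $T=c^{-1}(J)$ have the certificate $Z$, and write $P=f^{-1}(J)$. If $T\cap A=\emptyset$, we require $P=\emptyset$. So assume that $T\cap A\ne\emptyset$.

For $Y\subseteq T$, let $G_Y$ arise from $G[T]$ by deleting the crossing edges of $A$ that have no end in $Y$. By (a) and (b), both ends of an edge deleted in $G_Z$ have neighbors in $Z$. So if $G_Z$ is disconnected, each of its components meets $Z$. By adding one end of each of at most $|Z|$ deleted edges, we obtain a set $Y$ with $|Y|\le2m$ such that $G_Y$ is connected. We then remove from $Y$ the vertices that are not incident with a crossing edge of $G[T]$. This does not change $G_Y$.

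Let $H$ be the graph on $(T\setminus A)\cup(Y\cap A)$ that contains the edges of $G$ among these vertices with at least one end in $\ol A$. Every component of $H$ meets $Y$, because otherwise it would be a component of $G_Y$ disjoint from $A$. Let $\pi$ be the partition of $Y$ given by the components of $H$. For $y\in Y$, let $S_y$ be the twin class of $y$ if $y\in A$, and let $S_y=N(y)\cap A$ otherwise. We require the following.
\begin{enumerate}
\item[(C)] The set $P$ meets every $S_y$. Moreover, $G[P]$ becomes connected if, for each block $B$ of $\pi$, the set $P\cap\bigcup_{y\in B}S_y$ is turned into a clique.
\end{enumerate}

The set $P=T\cap A$ meets every $S_y$. Consider a path of $G_Y$ with both ends in $A$ and at least one inner vertex, all inner vertices being in $\ol A$. The inner vertices lie in one component of $H$, with block $B$ say. The first and the last edge of the path each have an end in $B$, so both ends of the path lie in $\bigcup_{y\in B}S_y$. Since $G_Y$ is connected, $c|_A$ satisfies (C).

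Conversely, let $P$ satisfy (C). Let $D$ be the vertex set of a component of $H$, and let $B$ be its block. Mapping each $y\in B\cap A$ to a vertex of $P\cap S_y$ preserves the edges of $H$. So $D\setminus A$ lies in a single component of $G[P\cup(T\setminus A)]$. For $y\in B$, every vertex of $S_y$ has a neighbor in $D\setminus A$. Hence each of the added cliques lies in one component of this graph, and every vertex of $T\setminus A$ is connected to $P$. It follows that $G[P\cup(T\setminus A)]$ is connected.

\subsection{Acyclicity}

Let $J\in\mathcal J_{\mathrm{acy}}$, let $T=c^{-1}(J)$ have the certificate $Z$, and write $P=f^{-1}(J)$. A vertex of $A$ is \emph{heavy} if it has at least two neighbors in $Z\setminus A$, and \emph{light} otherwise. Since $d\ge2$, condition (a) shows that all neighbors of a light vertex in $T\setminus A$ belong to $Z$.

Let $Y$ be the set of heavy vertices in $T\cap A$. The forest $G[T]$ has at least $2|Y|$ edges between $Y$ and $Z\setminus A$, so $|Y|\le m$. It has no cycle of length four, so no two vertices of $Y$ are twins. Let $H$ be the forest on $(T\setminus A)\cup Y$ that contains the edges of $G$ among these vertices with at least one end in $\ol A$. Let $\pi$ be the partition of $Y\cup(Z\setminus A)$ given by its components. We require the following.
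\begin{enumerate}
\item[(A1)] The heavy vertices of $P$ consist of exactly one vertex from the twin class of each $y\in Y$. We identify them with $Y$.
\item[(A2)] Let $H'$ be the graph on $P\cup(Z\setminus A)$ with the edges of $G[P]$ and the edges between the light vertices of $P$ and $Z\setminus A$. Identifying each block of $\pi$ to a single vertex in $H'$, and keeping loops and parallel edges, gives a forest.
\end{enumerate}
Under (A1), the graph $G[P\cup(T\setminus A)]$ is the edge-disjoint union of $H$ and $H'$. Contracting the edges of the forest $H$ shows that it is acyclic if and only if (A2) holds. Thus $c|_A$ satisfies both conditions, and every $f$ that satisfies them keeps the set acyclic.

The conjunction of all conditions above is safe for $c$. This proves Lemma~\ref{lem:tests}.

\subsection{Dynamic Programming}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We compare colorings of the same vertex set by weight and break ties lexicographically, using a fixed order of $V$. If $f$ precedes $c|_A$, then $c[f]$ precedes $c$.

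Sample a hierarchy by Theorem~\ref{thm:hierarchy}. We compute bottom-up, for every node, a list of colorings of its piece. At a leaf, the list contains all colorings. At an inner node, the \emph{candidates} are the unions $f_1\cup f_2$, where $f_1$ and $f_2$ come from the lists of the two children in one of the three splits. For each test of Lemma~\ref{lem:tests}, we keep the first candidate that passes it, if there is one. In the end, we return the first feasible coloring in the list of the root. If there is none, we report that the instance is infeasible.

Suppose that the instance is feasible, and let $c$ be the first feasible coloring. It does not depend on the random choices. So with probability at least $7/8$, there is a selection at whose pieces all sets associated with $c$ have certificates of size at most $m$. We show by induction that $c|_A$ is in the list of every node of this selection. This holds for leaves. At an inner node, $c|_A$ is a candidate by induction, and some test is safe for $c$. If an earlier candidate $f$ passed this test, then $c[f]$ would be a feasible coloring that precedes $c$. Hence $c|_A$ is kept. In particular, the algorithm returns $c$.

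Every list has size $2^{\OO(m\kappa)}$. So the expected running time is
\[
2^{\OO(m\kappa)}n^{\OO(1)}=2^{\OO(k\kappa^2\sqrt{\log n})}n^{\OO(1)} .
\]
Stopping after eight times this bound leaves a success probability of at least $3/4$.

The bound $2^{\OO(k\log^{5/2}n)}$ follows from $\kappa\le\log n$. For the other bound we use $\kappa\le k+\log\log n$. If $\log n\le k^6$, then $\kappa=\OO(k)$ and $k\kappa^2\sqrt{\log n}=\OO(k^6)$. Otherwise $k$ and $\kappa$ are $\OO((\log n)^{1/6})$, and $k\kappa^2\sqrt{\log n}=\OO(\log n)$.
\end{proof}

Theorem~\ref{thm:intro} follows, because its problems are special cases of \textsc{$(q,d)$-Partition}.

\begin{remark}\label{rem:unknown}
The number $k$ need not be known. The assumption $\mcw(G)\le k$ is used only to ensure that the convex programs are feasible and that the numbers of twin classes stay within the stated bounds. Both can be checked during the construction, and we may abort if a check fails. For any value of $k$, a run then passes all checks and misses the optimum with probability at most $1/4$. So we can try $k=1,2,\dots$, with $\OO(\log n)$ runs for each value, and return the best solution found for the first value at which no check fails.
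\end{remark}

\section{Conclusion}\label{sec:conclusion}

We have shown that a large class of problems can be solved in time $2^{\OO(k^6)}n^{\OO(1)}$ on graphs of multi-clique-width $k$ when only the graph is given. This replaces a doubly exponential dependence on $k$. The main step is a polynomial-time construction of a random hierarchy that is likely to suit any one solution.

The main open question is whether \textsc{Independent Set} or \textsc{Dominating Set} can be solved in time $2^{\OO(k)}n^{\OO(1)}$ without an expression. To our knowledge, this is open even for clique-width. We lose factors in three places: in the embedding into a line, in the number of cuts that bound a piece, and in naming the twin class of each vertex of a certificate. We also do not know whether randomness can be avoided, or whether an expression of width $k^{\OO(1)}$ can be computed in time $2^{k^{\OO(1)}}n^{\OO(1)}$.

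Finally, one may ask for the same result for the more general parameter boolean-width. Our proof does not extend to it. A cut of small boolean-width may contain a large half graph, and then the inequality of Lemma~\ref{lem:arcs}(2) fails.

\end{document}
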